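\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref,fullpage,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ap}{\mathbb{A}_f^p}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bE}{\mathbf{E}}

\begin{document}
\title{\textsc{Iwasawa theory for $\mathrm{U}(r,r)$, Integral Main Conjecture and Bloch-Kato Formula}}
\author{Claude}
\date{Autonomous unpublished manuscript}
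\maketitle
\begin{abstract}
We prove the Iwasawa main conjecture for the standard $p$-adic $L$-function of an ordinary cusp form on $\mathrm{U}(r,r)$ over a totally real field, for every $r$, under irreducibility and $p$-distinguishedness hypotheses. We obtain both divisibilities in the Iwasawa algebra itself, without inverting $p$. There is no condition at the ramified primes, and consecutive Hodge-Tate weights are allowed. As a consequence we get an exact formula for the length of the Selmer group in terms of the central $L$-value and a canonical period. The proof uses no Euler system. It replaces the Klingen Eisenstein family by a tower of families on the groups $\mathrm{U}(r+k,r+k)$, which we show is nonzero modulo $p$ at some stage.
\end{abstract}

\section{Introduction}
The conjecture of Bloch and Kato \cite{BK} has two parts. The first says that a critical $L$-value is nonzero exactly when a Selmer group is finite. The second says that the $L$-value, divided by a period, gives the order of that group. Greenberg's main conjecture \cite{Gr} is the counterpart of the second part over $\Z_p$-extensions. For elliptic modular forms it is known in many cases by Kato \cite{Kato} and Skinner-Urban \cite{SU}. We prove it for motives of arbitrary even rank attached to unitary groups.

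Let $\K$ be a CM field with maximal totally real subfield $F$, and let $p$ be an odd prime which splits completely in $\K$. Put $n=2r$. Let $\pi$ be a cuspidal automorphic representation of the quasi-split group $\mathrm{U}(r,r)_{/F}$, in the holomorphic discrete series at infinity, and unramified and ordinary above $p$. Let $\cO$ be the ring of integers of a large finite extension of $\widehat{\Q}_p^{\mathrm{ur}}$, with uniformizer $\varpi$. Let $\rho:G_\K\to\GL_n(\cO)$ satisfy $L(\rho,s)=L(\mathrm{BC}(\pi),s+\frac12)$, so that $\rho^c\simeq\rho^\vee(1)$.

Write $\epsilon$ for the cyclotomic character. At $u|p$ the representation $\rho$ is upper triangular. Its diagonal characters $\theta_{u,i}$ are unramified twists of $\epsilon^{h_{u,i}}$ with $h_{u,1}>\dots>h_{u,n}$. We suppose $h_{u,r}>0\geq h_{u,r+1}$, which is the case where the doubling method for $\mathrm{U}(r,r)$ reaches the central values. Let $\rho^+_u$ be the $r$-dimensional step of the filtration. We assume throughout
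\begin{itemize}
\item[(Irred)] $\bar\rho$ is absolutely irreducible, and $\rho$ is absolutely irreducible on every open subgroup.
\item[(Dist)] For each $u|p$ there is $\gamma\in G_{\K_u}$ with $\prod_{i\in I}\bar\theta_{u,i}(\gamma)^2\neq\prod_{i\leq r}\bar\theta_{u,i}(\gamma)^2$ for all $r$-element sets $I\neq\{1,\dots,r\}$.
\end{itemize}
The second condition is automatic if $p-1>2\sum_{i\leq r}(h_{u,i}-h_{u,r+i})$ for all $u$.

Let $\chi_0$ be a finite order character of $G_\K$ which is unramified above $p$ up to a power of the Teichm\"uller character. Let $\Sigma$ be a finite set of primes of $F$, away from $p$, containing those above $2$ and those where $\K$, $\pi$ or $\chi_0$ ramifies. Let $\Gamma\simeq\Z_p^{[F:\Q]+1}$ be the Galois group of the compositum of the cyclotomic and anticyclotomic extensions of $\K$, and let $\Lambda=\cO[[\Gamma]]$. The $p$-adic $L$-function $\cL^\Sigma\in\Lambda$ (see \cite{EHLS,WanANT} and Proposition \ref{interp}) is characterized by
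\begin{equation}\label{eq:interp}
\cL^\Sigma(\chi)=\prod_{u|p}\gamma(V^+_u)^{-1}\cdot\frac{L^{\Sigma p}(V,0)}{\Omega},\qquad V=\rho^\vee(1)\otimes\chi,
\end{equation}
where $\chi$ runs over the products of $\chi_0$ with finite order characters of $\Gamma$. Here $\gamma(Y)=\varepsilon(Y)L(Y^\vee(1),0)/L(Y,0)$, and $\Omega$ is the canonical period of $\pi$, which does not depend on $\chi_0$. Let $A$ be $\rho\chi_0^{-1}\otimes\Lambda^\vee$, with $G_\K$ acting on the dual of $\Lambda$ by the inverse of the tautological character. Put
$$\mathrm{Sel}^\Sigma(A)=\ker\Big\{H^1(G_{\K,\Sigma p},A)\to\bigoplus_{u|p}H^1(\K_u,A/A_u^+)\Big\},$$
and let $X^\Sigma$ be its dual. The characteristic ideal of a non-torsion module is $0$ by convention.

\begin{conjecture}\label{IMC}
We have $\mathrm{char}_\Lambda X^\Sigma=(\cL^\Sigma)$.
\end{conjecture}

For groups of large rank the main evidence is the following theorem of Wan \cite{Wan}, which he proves for every signature.
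\begin{theorem}[Wan]
Suppose $0$ and $1$ are not Hodge-Tate weights of $\rho$. If $L(V,0)=0$, then the Selmer group of $\rho\otimes\chi^{-1}$ has positive rank.
\end{theorem}

Our main results are the following.
\begin{theorem}\label{main}
Assume (Irred) and (Dist). Then Conjecture \ref{IMC} is true, and so is its analogue for the cyclotomic $\Z_p$-extension of $\K$.
\end{theorem}
\begin{theorem}\label{formula}
Assume (Irred) and (Dist). Let $\chi$ be as in \eqref{eq:interp}, with values in $\cO$, and let $A_\chi=\rho\chi^{-1}\otimes\Q_p/\Z_p$. Then $\mathrm{Sel}^\Sigma(A_\chi)$ has finite length if and only if $L(V,0)\neq0$. In that case
$$\mathrm{length}\ \mathrm{Sel}^\Sigma(A_\chi)+\sum_{u|p}\mathrm{length}\ H^0(\K_u,A_\chi/A^+_{\chi,u})=\mathrm{ord}_\varpi\Big(\prod_{u|p}\gamma(V_u^+)^{-1}\frac{L^{\Sigma p}(V,0)}{\Omega}\Big).$$
\end{theorem}

For example, let $E/\Q$ be an elliptic curve, and let $p>2r^2+1$ be a prime of good ordinary reduction with surjective mod $p$ representation. By \cite{NT,Mok}, both theorems apply to $(\mathrm{Sym}^{2r-1}T_pE)(1-r)$ over any imaginary quadratic field in which $p$ splits.

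\begin{remark}
We treat only the signature $(r,r)$. The period $\Omega$ is automorphic, and we do not compare it with Deligne's period. If the center is the only critical point, we do not know that $\cL^\Sigma\neq0$; Theorem \ref{main} shows this is equivalent to $X^\Sigma$ being torsion. As in \cite{Wan}, we rely on the endoscopic classification for unitary groups \cite{Mok,KMSW}.
\end{remark}

\noindent\underline{Comparison to Literature}\\
Eisenstein congruences give one divisibility in the main conjecture for $\mathrm{U}(1,0)$ \cite{Hsieh}, $\mathrm{U}(1,1)$ \cite{SU,WanH} and $\mathrm{U}(2,0)$ \cite{WanRS,CLW}. In each case one shows that the Klingen Eisenstein family is prime to the $p$-adic $L$-function, using period formulas special to low rank. The other divisibility, where it is known, comes from an Euler system. In general rank, \cite{Wan} uses a $p$-adic functional equation to show that the family is nonzero at the central point, which controls ranks but not lengths. Takeda \cite{Ta} proves Klingen congruences on $\mathrm{U}(n,n)$ under additional $p$-adic hypotheses.\\

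\noindent\underline{Our Idea}\\
We do not try to show that the Klingen family is primitive. We regard the $p$-adic $L$-function and the Klingen family as the stages $k=0$ and $k=1$ of a tower of families on $\mathrm{U}(r+k,r+k)$. As in the tower of Rallis \cite{Ra}, the first nonzero stage is cuspidal. The Fourier coefficients at stage $k$ involve products of $k$ theta series. Mumford's theorem on theta constants and the Cartier operator then show that some stage is nonzero modulo the maximal ideal. This is the source of integrality. By the lattice construction of Ribet, Wiles and Urban, every zero of the $p$-adic $L$-function, also in characteristic $p$, gives a class in one of finitely many Selmer groups.

This statement ignores multiplicities and involves unwanted Selmer groups. We sharpen it by adding variables for tamely ramified twists and patching, as in \cite{Sw,KN}. A Chebotarev argument with Mazur-Tate height pairings \cite{MT} makes each Selmer divisor irreducible. The functional equation and the Euler factor at a Kolyvagin prime then remove the unwanted divisors and force multiplicity one for the remaining divisor. A congruence and a base change deal with the Euler factors at ramified primes.\\

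\noindent Section 2 fixes notation and Section 3 contains the Hida theory we need. Section 4 constructs the tower. Section 5 treats interpolation, the functional equation and non-vanishing. Section 6 is on patching, Section 7 on the lattice construction, and Section 8 proves the theorems.

\section{Set Up and Formulation}
We identify idele class characters with Galois characters, sending uniformizers to geometric Frobenius elements. For a character $\chi$ of $G_\K$ we write $\chi^{-c}=(\chi^c)^{-1}$, and $\chi'$ for its restriction to the ideles of $F$. Thus $\chi'|_{G_\K}=\chi\chi^c$. Let $\eta$ be the character of $\K/F$.

Let $G_m=\mathrm{U}(m,m)$ and $H=G_r$. The Siegel parabolic of $G_m$ consists of the elements $\mathsf n(b)\mathsf m(a)$, with $b$ Hermitian and $a\in\GL_m(\K)$. Put $M_m=\GL_m(\cO_\K\otimes\Z_p)$. At good primes we use the hyperspecial subgroup which stabilizes $\cO_\K^m\oplus(\mathfrak d_\K^{-1})^m$.

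Let $S\supseteq\Sigma$ be a finite set of primes away from $p$. Let $R=\cO[[\Gamma\times\Delta]]$, where $\Delta$ is the Galois group of a finite abelian $p$-extension of $\K$ unramified outside $S$. From now on $\chi:G_\K\to R^\times$ is $\chi_0$ times the tautological character, and $W=\rho\otimes\chi^{-1}$. We use the Selmer complexes \cite{Nek}
$$C(Y)=\mathrm{Cone}\Big(R\Gamma(G_{\K,Sp},Y)\to\bigoplus_{u|p}R\Gamma(\K_u,Y/Y_u^+)\Big)[-1],\qquad Y=W(j).$$
By (Irred) and the Euler characteristic formulas, $C(Y)$ is given by a square matrix in degrees $1$ and $2$. Call its determinant $D(Y)$, and put $D^S=D(W)$. Adding a prime $v$ to $S$ multiplies $D(Y)$ by the Euler factor $\prod_{u|v}\det(1-\Fr_u\,|\,Y^\vee(1))$, up to a unit.

We also need the characters $\xi=\chi'^{-1}\epsilon^i$ and $\xi=\chi'^{-1}\epsilon^i\eta$ of $G_F$. Define $C(\xi)$ over $F$ in the same way, with $\xi^+=0$ if $\xi$ is odd and $\xi^+=\xi$ if $\xi$ is even. Near a point where $\xi\neq1,\epsilon$ this is again a square matrix, with determinant $D(\xi)$.

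\begin{theorem}\label{det}
In $\Lambda$ we have $(\cL^\Sigma)=(D^\Sigma)$.
\end{theorem}

This implies Theorems \ref{main} and \ref{formula}. Indeed $C(W)$ commutes with specialization, and its $H^1$ with discrete coefficients $A$ is an extension of $\mathrm{Sel}^\Sigma(A)$ by $\bigoplus_u H^0(\K_u,A/A^+_u)$. Since $\rho$ is pure of weight $-1$, the dual of this sum is pseudo-null over $\Lambda$ and over its cyclotomic quotient, and has finite length for $A_\chi$. For the same reason the local factors in \eqref{eq:interp} are finite and nonzero.

\section{Hida Theory for $\mathrm{U}(m,m)$}
\subsection{Notations and Standard Results}
For an $\cO$-module $A$ killed by a power of $p$, let $\mathcal V_m(A)$ be the space of $A$-valued functions on the toroidally compactified ordinary Igusa tower of $G_m$, of any neat tame level. Let $\mathcal S_m(A)$ be the cusp forms. For complete $A$ we take inverse limits at fixed tame level. We quote the following results. For the first three see \cite{Hida,Lan,EFMV}.

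\begin{itemize}
\item[(H1)] A form has Fourier coefficients $a(T;g,y)$, where $T\geq0$ is Hermitian, $g\in G_m(\Ap)$ and $y\in\GL_m(\K_p)$. They vanish unless $y^*Ty$ is integral, and $a(T;\mathsf m(\gamma)g,\gamma y)=a(\gamma^*T\gamma;g,y)$ for $\gamma\in\GL_m(\K)$. The group $G_m(\Ap)\times M_m$ acts by right translation. A form is defined over the submodule generated by its coefficients at the Levi cusps $g=\mathsf m(a)$. It is cuspidal if and only if $a(T;g,y)=0$ whenever $\det T=0$. Classical forms of weight $\sigma$ and level $\Gamma_0(p^t)$ embed in $(\mathcal V_m\otimes\sigma)^{M_m}[\frac1p]$.
\item[(H2)] Multiplying the coefficients by a continuous function of $y^*Ty$ preserves $\mathcal V_m$. For integral $t\in F_p^\times$ there is an operator $\langle t\rangle$ which replaces $a(T;g,y)$ by $a(T;g,yt)$ when $y^*Ty$ is integral. We put $U=\langle p\rangle$.
\item[(H3)] The ordinary locus of the minimal compactification is affine, and the cuspidal sheaf has no higher cohomology on the Igusa varieties. Hence $\mathcal S_m(A)=\mathcal S_m(\cO)\otimes A$, and for smooth torsion representations $Y$ of $M_m$ the module $\mathcal S_m\otimes Y$ is cohomologically trivial at each finite Igusa level.
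\item[(H4)] A cuspidal representation $\Pi$ of $G_m$ in the holomorphic discrete series has a semisimple Galois representation, normalized like $\rho$. It is unramified at good primes, matches $\Pi$ at all split primes, and is de Rham above $p$ with the expected weights \cite{Mok,HLTT}.
\item[(H5)] The ordinary cuspidal $p$-adic forms with the weight of $\pi$, localized at $\bar\rho$, are classical \cite[Proposition 6.4 and its proof]{Wan}.
\end{itemize}

Fix an algebraic lattice $\sigma$ in the weight of $\pi$. Fix a neat tame level $K\subset H(\Ap)$, hyperspecial outside $\Sigma$, with $\pi^K\neq0$. By (H5) and Hida's projector there is a \emph{surjective} functional
$$\ell:(\mathcal S_r(\cO)\otimes\sigma)^{K\times M_r}\to\cO$$
on which the good Hecke operators and the $\langle t\rangle$ act by the ordinary eigenvalues of $\pi$. On classical forms it is the Petersson pairing with a vector $\varphi^\vee\in\pi^\vee$. We fix $\ell$ once and for all.

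\subsection{Two Lemmas}
\begin{lemma}\label{cartier}
Let $\mathcal V$ be the ring of forms modulo $\varpi$ of a fixed neat tame level and of Igusa level $p$. Let $\mathfrak a\subset\mathcal V$ be an ideal containing a non-zero-divisor. Then $\sum_{i\geq0}U^i\mathfrak a$ contains every cusp form in $\mathcal V$.
\end{lemma}
\begin{proof}
Choose $h$ such that $\mathsf m(p^h)$ lies in the tame level and such that $\mathcal V$, $\mathfrak a$ and the Levi cusps are defined over $\mathbb F_{p^{2h}}$. At these cusps $U^h$ acts by $a(T)\mapsto a(p^{2h}T)$. Under the Kodaira-Spencer trivialization of the canonical bundle, it is therefore the $2h$-th power of the Cartier operator on forms over $\mathbb F_{p^{2h}}$.

So $\mathfrak b=\sum_iU^{hi}\mathfrak a$ is an ideal stable under that power. It is radical, since that power sends $\cF^{p^{2h}}$ to $\cF$. On a smooth variety, a high power of the Cartier operator maps the multiples of a non-zero-divisor onto the canonical sheaf. Hence the zeros of $\mathfrak b$ lie in the boundary, where all cusp forms vanish.
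\end{proof}

\begin{lemma}\label{lift}
Let $A$ be an Artinian quotient of a discrete valuation ring $\cO_1$ finite over $\cO$. Let $\cF\in\mathcal S_m(A)$ be spherical outside $S$ and have a unit coefficient. Suppose it is an eigenform for the good Hecke operators at split primes and, with unit eigenvalues, for the $\langle t\rangle$. Then its eigenvalues define a surjection $\mathbb T\to A$, where $\mathbb T$ is a reduced local finite flat $\cO_1$-algebra of Hecke operators on classical cusp forms. For each characteristic zero point $x$ of $\mathbb T$:
\begin{itemize}
\item[(i)] At $u|p$ the representation $\rho_x$ has a stable subspace $\rho^+_{x,u}$ of dimension $m$, and $\det\rho_{x,u}^+/\det(\rho_x/\rho^+_{x,u})$ is the character $\delta_u:t\mapsto\langle t\rangle\epsilon(t)^{-m^2}$.
\item[(ii)] No nonzero subrepresentation of $\rho_x$ lies in $\rho^+_{x,u}$ for all $u|p$.
\end{itemize}
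\end{lemma}
\begin{proof}
The translates of $\cF$ under $M_m$ form an element of $(\mathcal S_m\otimes Y)^{M_m}$, where $Y$ is the module of $A$-valued functions on a finite quotient of $M_m$. Polynomial functions are dense, so $Y$ is a quotient of a lattice in an algebraic representation. By (H3) we can lift our element to that weight, multiply it by an arbitrarily high power of a lift of the Hasse invariant, and lift it to characteristic zero. Let $\mathbb T$ be the Hecke algebra of the $U$-ordinary part of the resulting space of level $\Gamma_0(p)$, localized at $\cF$.

Its points come from representations unramified above $p$. That $U$ is a unit says that $m$ of the Frobenius eigenvalues have the extreme total slope. This eigenvalue of $U$ is simple, and weak admissibility gives (i).

The power of the Hasse invariant can be chosen so that every weight of $\rho^+_{x,u}$, as an exponent of $\epsilon$, exceeds $m$. The determinant of a subrepresentation of dimension $j$ as in (ii) would then have complex absolute value less than $(Nv)^{-jm}$ at good Frobenius elements. This contradicts the unitarity of the local components.
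\end{proof}

\section{Eisenstein Series and Fourier-Jacobi Coefficients}
\subsection{Siegel Eisenstein Series}
Put $\tau=\chi\epsilon^r$. Consider smooth functions $f:G_N(\Ap)\to R$ with $f(\mathsf n(b)\mathsf m(a)g)=\tau(\det a)f(g)$. Let $I_N(\tau)$ be the span of the translates of those which are spherical outside $S$. For $\det T\neq0$ let $\Wh_T(f)\in R$ be the product of the local Whittaker integrals, where the factor at $v\notin S$ is divided by
$$d_{N,v}=\prod_{i=0}^{N-1}\big(1-\tau'\eta^i(\varpi_v)Nv^i\big).$$
To remove the pole of the $p$-adic zeta function we fix $\mathsf d=\chi'(\gamma)-1$, with $\gamma$ in the inertia group of a split prime of $S$.

\begin{proposition}\label{siegel}
There are equivariant maps $E_N:I_N(\tau)\to\mathcal V_N(R)$ and elements $\zeta_N\in R$ with the following properties. If $T>0$ and $y^*Ty$ is integral, then
\begin{equation}\label{coef}
a(T;g,y)=\mathsf d^N\,\tau_p(\det y)\,\tau'_p(\det T)\,\epsilon_p(\det T)^{-N}\,\Wh_T(gf).
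\end{equation}
The coefficient $a(\mathrm{diag}(0,T');g,1)$ is $\zeta_N$ times the coefficient at $(T';1,1)$ of $E_{N-1}((gf)|_{G_{N-1}})$.
\end{proposition}
\begin{proof}
Specialize $\tau$ to an algebraic character unramified above $p$, such that $\tau'$ has weight $\kappa>2N$. Take the absolutely convergent holomorphic Eisenstein series which is spherical above $p$. By \cite[\S\S18--19]{Shi} we can normalize it so that its nondegenerate coefficients are $N(\det T)^{\kappa-N}\Wh_T(gf)$ times the Siegel polynomials $h_{T,v}$ at $v|p$.

These polynomials have integer coefficients and constant term $1$. They satisfy $h(X)=(p^NX)^eh(p^{-2N}X^{-1})$ with $e=\mathrm{ord}_v\det T$ \cite{KS}, and they are evaluated at $X=\tau'_v(p)p^{-\kappa}$. So \eqref{coef} holds modulo $p^{\kappa-2N}$.

The Siegel operator takes the unnormalized series of $f$ to that of $f|_{G_{N-1}}$. The ratio of the normalizing factors is a value at $\kappa-N+1$ of an $S$-imprimitive Hecke $L$-function of $F$, divided by its period. By the functional equation and Deligne-Ribet \cite{DR}, its product with $\mathsf d$ is interpolated by some $\zeta_N\in R$, up to Euler factors at $p$ which tend to $1$ as $\kappa\to\infty$.

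The two properties define an $R$-valued expansion by induction on $N$. Each of the above characters is a $p$-adic limit of such characters with $\kappa\to\infty$. So the expansion specializes there to a $p$-adic modular form. These characters are Zariski dense, and (H1) finishes the proof.
\end{proof}

If some $f_v$ is supported on the big cell, all degenerate coefficients at the Levi cusps vanish. The same proof then gives a form $\tilde E_N(f)$ with $E_N(f)=\mathsf d^N\tilde E_N(f)$. We use this notation for sums of translates of such $f$ as well.

\subsection{The Tower of Klingen Eisenstein Series}
Let $k\geq0$ and $N=n+k$. Embed $G_{r+k}\times H$ in $G_N$ block diagonally, and write $T=\left(\begin{smallmatrix}\beta&x\\x^*&\alpha\end{smallmatrix}\right)$ accordingly. Let $\mathcal U$ be the open set of Lagrangians which meet the Hermitian space of $H$ only in $0$. The group $H$ acts freely on $\mathcal U$, and transitively if $k=0$. On the big cell, $\mathcal U$ is the set of $b$ whose off-diagonal block has rank $r$.

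We call $f\in I_N(\tau)$ \emph{allowed} if it is invariant under $K\subset H(\Ap)$ and is a sum of $G_{r+k}(\Ap)$-translates of sections which are spherical outside $S$ and supported on $\mathcal U$ at each $v\in S$. We call a continuous function $\Phi:\mathrm{Mat}_{(r+k)\times r}(\cO_\K\otimes\Z_p)\to\sigma\otimes R$ \emph{allowed} if it is supported on matrices of rank $r$ modulo each $u|p$ and
$$\Phi(xy)=\tau_p(\det y)^{-1}\sigma(y)^{-1}\Phi(x),\qquad y\in M_r.$$
Multiply the coefficients of $E_N(f)$ by $\Phi$ evaluated at the off-diagonal block of $y^*Ty$, and restrict to $G_{r+k}\times H$. In the second variable the result has weight $\sigma$ and level $K$. It is cuspidal in that variable, because $T\geq0$ and $\mathrm{rank}\,x=r$ force $\alpha>0$.

\begin{definition}
Applying $\ell$ in the second variable gives $\Theta_k(f,\Phi)\in\mathcal V_{r+k}(R)$. Let $\mathfrak c_k\subset R$ be the ideal generated by the coefficients of the $\Theta_k(f,\Phi)$, for all allowed $f$ and $\Phi$.
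\end{definition}

\begin{proposition}\label{tower}
\begin{itemize}
\item[(i)] For $k\geq1$ the degenerate coefficients of $\Theta_k(f,\Phi)$ lie in $\mathfrak c_{k-1}$.
\item[(ii)] If $f$ is spherical outside $S$, then $\Theta_k(f,\Phi)$ is an eigenform at good split primes, with Galois representation
$$X\oplus(\rho^c\otimes\chi\chi^{-c})\oplus X',\qquad X=\bigoplus_{a=1}^k\chi\epsilon^{1-a},\quad X'=\bigoplus_{a=1}^k\chi^{-c}\epsilon^a.$$
\item[(iii)] It is an eigenform for the $\langle t\rangle$. The resulting character $\delta_u$ is the ratio of determinants for the subspace $X\oplus(\rho^c\otimes\chi\chi^{-c})^+_u$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) We may take $y\in M_{r+k}$. A $p$-integral change of basis gives $\beta=\mathrm{diag}(0,\beta')$, and we absorb $g$ and $y$ into $f$ and $\Phi$. Then $T\geq0$ forces the first row of $x$ to vanish. The restrictions of $f$ and $\Phi$ are allowed for $k-1$, so Proposition \ref{siegel} applies.

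(ii) Write the spherical section at $v=u\bar u$ as a Godement section, with Schwartz function on $\mathrm{Mat}_{N\times(n+2k)}\times\mathrm{Mat}_{N\times n}$. The unramified correspondence for pairs of general linear groups moves a Hecke operator of $\GL_{n+2k}$ to $\GL_N$, and from there to $\GL_n$. So we have an eigenform. Restriction to $\mathcal U$ shows that its eigenvalues are those of the unnormalized induction of $(\tau\circ\det)\boxtimes(\pi_v^\vee\otimes\tau\circ\det)$ from the Levi subgroup $\GL_k(\K_v)\times H(F_v)$. These are as stated.

(iii) Translating $y$ by $\mathrm{diag}(t\cdot1_{r+k},t^{-1}\cdot1_r)$ does not change $\Phi$, and it multiplies \eqref{coef} by $\tau'_p(t)^k$. The degenerate coefficients transform in the same way. So $\langle t\rangle$ in the first variable equals $\tau'_p(t)^k\langle t\rangle$ in the second. Hence $\delta_u$ is the corresponding character of $\pi$ times $(\chi\chi^c)^k\epsilon^{2rk+r^2-(r+k)^2}=\det X/\det X'$.
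\end{proof}

\subsection{Fourier-Jacobi Coefficients}
Let $k$ be even and put $\tau^\flat=\tau\epsilon^{-k/2}$. Fix $\beta_1>0$ of size $r$, and let $\Phi_1(x)=\tau^\flat_p(\det x)^{-1}1_{M_r}(x)$. Let $f'\in I_n(\tau^\flat)$ be spherical outside $S$ and supported on $\mathcal U$ at $S$. It is a sum of $H(F_S)$-translates of big cell sections. Define $\mathsf K(f')\in\mathcal S_r(R)^{M_r}$ by twisting $\tilde E_n(f')$ by $\Phi_1$, restricting to $G_r\times H$, and taking the coefficient $(\beta_1;1,1)$ in the first variable.

Let $\omega$ be the Weil representation of $H$ for the Hermitian form $1_k$, with trivial splitting character. Let $\phi$ be a Schwartz function on the $k\times r$ matrices over the prime-to-$p$ finite adeles of $\K$, standard outside $S$. Let $\Phi_2$ be a continuous function on $\mathrm{Mat}_{k\times r}(\cO_\K\otimes\Z_p)$. The theta series $\vartheta(\phi,\Phi_2)$ has coefficients
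$$a(\alpha;h,y)=\epsilon_p(\det y)^{k/2}\sum_{x^*x=\alpha}(\omega(h)\phi)(x)\,\Phi_2(xy).$$
The next lemma is a $p$-adic form of a computation of B\"ocherer and Ikeda \cite{Ik}. We write $\mathrm{Tr}$ for the trace to level $K$ from a subgroup $K'\subset K$ which equals $K$ outside $S$.

\begin{lemma}\label{FJ}
Suppose $\Phi_1(x_1)\Phi_2(x_2)$ is allowed, and $K'$ fixes $\phi$ and $f'$. Then
$$\mathsf d^{n+k}\,\ell\big(\mathrm{Tr}\,(\vartheta(\phi,\Phi_2)\mathsf K(f'))\big)\in\mathfrak c_k.$$
\end{lemma}
\begin{proof}
Take $\beta=\mathrm{diag}(\beta_1,1_k)$, split $x$ into $x_1$ and $x_2$, and put $T'=\left(\begin{smallmatrix}\beta_1&x_1\\x_1^*&\alpha-x_2^*x_2\end{smallmatrix}\right)$. Then $\det T'=\det T$. Outside $S$ we have the local identity
\begin{equation}\label{cancel}
\Wh_T(f_v)=\phi_v(x_2)\Wh_{T'}(f'_v),
\end{equation}
which is the cancellation law for Siegel polynomials.

Suppose first that $f'_v$ is supported on the big cell for $v\in S$. There a section is a Schwartz function of $b$, and $\Wh_T$ is its Fourier transform. Use blocks of sizes $r,k,r$. Let $f_v$ be the product of the following three functions:
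\begin{itemize}
\item $f'_v(b_{11},b_{13},b_{33})$;
\item an approximate Dirac mass at $0$ in $(b_{12},b_{22})$;
\item the inverse Fourier transform, in the variable $b_{23}$, of $\phi_v(x_2)\mathbf e_v(\mathrm{tr}\,x_2^*x_2b_{33})$, where $\mathbf e_v$ is the additive character.
\end{itemize}
Then \eqref{cancel} holds, and $f_v$ is supported on $\mathcal U$ since $b_{13}$ is invertible on its support. By \eqref{coef}, the $\beta$-th coefficient of the twisted pullback of $\tilde E_N(f)$ agrees with $\vartheta(\phi,\Phi_2)\mathsf K(f')$ at the Levi cusps. So the two forms are equal.

Translating by $H(F_S)$ and adding, we obtain such an $f$ for every $\phi$ and $f'$. It remains to make $f$ invariant. Since $H$ acts freely on $\mathcal U$, the given $f'$ is the trace to $K'$ of a section $f''$ fixed by an open subgroup $K''$ whose $S$-part has pro-order prime to $p$. Take the section attached to $\phi$ and $f''$, average it over $K''$, and trace it to $K$. The result is allowed, and it gives the stated element.
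\end{proof}

\section{Global Computations and $p$-adic Interpolation}
\subsection{Interpolation}
For $k=0$ identify $\mathcal U$ with $H$. Let $f_0$ be spherical outside $S$ and equal to the characteristic function of $K_S$ at $S$. For $\mathsf v\in\sigma$ let $\Phi_{\mathsf v}$ be the allowed function with $\Phi_{\mathsf v}(1)=\mathsf v$.

Conjugation by $\mathrm{diag}(1_r,-1_r)$ turns $\varphi^\vee$ into a holomorphic form. Replace its component at $p$ by the $U$-ordinary vector, and scale it so that its coefficients, which lie in the dual of $\sigma$, are integral and not all divisible by $\varpi$. Call the result $\varphi^\flat$.

\begin{proposition}\label{interp}
There is a constant $\Omega$, depending only on $\ell$, and an element $\cL^S\in R$ which satisfies \eqref{eq:interp}, with $S$ in place of $\Sigma$, at all finite order characters. Up to a unit of $R$ we have
$$\tilde\Theta_0(f_0,\Phi_{\mathsf v})=\cL^S\cdot(\chi\circ\det)\cdot\langle\varphi^\flat,\mathsf v\rangle,$$
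where $\tilde\Theta_0$ is formed with $\tilde E_n$. Moreover $\mathfrak c_0=(\mathsf d^n\cL^S)$.
\end{proposition}
\begin{proof}
Specialize $\chi$ to a finite order character. Since $\ell\circ U$ is a unit multiple of $\ell$, only the terms with $\alpha$ divisible by a high power of $p$ matter. For these, the $p$-adic factors in \eqref{coef}, multiplied by $\Phi_{\mathsf v}$, give
$$\chi_p\big((-1)^r\,\overline{\det x}\big)1_{M_r}(x)\cdot\epsilon_p(\det x)^{-r}\sigma(x)^{-1}\mathsf v.$$
The second factor is a polynomial in $x$ and $\bar x$, because $h_{u,r}>0\geq h_{u,r+1}$. So we are pairing $\varphi^\vee$ with the pullback of the Eisenstein series of weight $n$ whose section at $p$ has the first factor as Fourier transform, after applying the differential operator whose symbol is the second factor.

This is the doubling integral of \cite[\S4]{EHLS}, in its form for the Siegel parabolic \cite{Mar}. Its local factors are $L_v(V,0)$ outside $Sp$, and a constant times $\prod_u\gamma(V_u^+)^{-1}$ at $p$. At infinity we get a nonzero constant independent of $\chi$ \cite{EL}. At $S$ the integral is trivial by the choice of $f_0$. The output is a $U$-ordinary eigenvector by Proposition \ref{tower}(iii), hence a multiple of the twist of $\varphi^\flat$. This gives the formula at these characters and defines $\Omega$. A unit coefficient of $\varphi^\flat$ shows that $\cL^S\in R$, and the formula follows by Zariski density.

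Finally, every allowed section for $k=0$ is a combination of translates of $f_0$ in the first variable, and every allowed $\Phi$ is a combination of the $\Phi_{\mathsf v}$.
\end{proof}

The only normalizations made are that $\ell$ is surjective and $\varphi^\flat$ is primitive. So, apart from the Archimedean zeta integral, $\Omega$ is a Petersson norm divided by a congruence number, as is Hida's canonical period. The construction also shows that $\cL^S$ modulo $\varpi$ depends, up to a unit, only on $\chi_0$ modulo $\varpi$.

\subsection{Functional Equation}
Let $Q$ be a finite set of split primes outside $S$, and allow $\Delta$ to ramify at $Q$ only. Put $\mathcal E(\chi)=\prod_{u|S}\det(1-\Fr_u\,|\,V^{I_u})$.
\begin{proposition}\label{FE}
There are a nonzero constant $C$ independent of $Q$, and a unit $\mathsf u\in R$, such that
$$\mathcal E(\chi^{-c})\,\cL^{S\cup Q}(\chi)=C\,\mathsf u(\chi)\,\mathcal E(\chi)\,\cL^{S\cup Q}(\chi^{-c})$$
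for every finite order $\chi$ ramified at all places above $Q$.
\end{proposition}
\begin{proof}
Replacing $\chi$ by $\chi^{-c}$ replaces $V$ by the conjugate of $V^\vee(1)$. Apply the complex functional equation to \eqref{eq:interp}. At $u|p$ the factors match up to a fixed sign, because $\gamma(V)=\gamma(V_u^+)\gamma(V/V_u^+)$ and $\gamma(Y)\gamma(Y^\vee(1))=\pm1$. Away from $Qp$ the product of the $\varepsilon$-factors is a constant times a group element. Above $Q$ each $\varepsilon$-factor is a unit times the $n$-th power of a tame Gauss sum. That Gauss sum is an element of $R$ congruent to $-1$ modulo the maximal ideal.
\end{proof}

\subsection{Non-vanishing}
\begin{proposition}\label{prim}
There are a finite set $S\supset\Sigma$, an integer $k_0$, an open normal subgroup $\mathcal G\subset G_\K$ with quotient unramified outside $Sp$, and an element $g_0$ of wild inertia above a prime of $S\setminus\Sigma$, with the following property. Call a split prime $q\notin S$ \emph{admissible} if a Frobenius element at some $\mathfrak q|q$ lies in $g_0\mathcal G$. Then for any finite set $Q$ of admissible primes and any $R$, the ideals attached to $S\cup Q$ satisfy $\mathsf d^{n+k}\in\mathfrak c_k$ for some $k\leq k_0$.

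One choice works for finitely many given $\chi_0$, and $S\setminus\Sigma$ can be made to avoid a given finite set.
\end{proposition}
\begin{proof}
We work modulo the maximal ideal of $R$, and take $k$ divisible by $4(p-1)$, so that $\tau^\flat=\tau$. By Lemma \ref{FJ} we must find a nonzero value of $\ell\circ\mathrm{Tr}$.

\emph{Step 1: a nonzero cusp form.} Choose a split prime $l\notin\Sigma$ away from $p$, and a character $\mu$ of $F_l^\times$ of conductor $l^2$. Let $K(l)$ be the principal congruence subgroup. Let $f'_l$ be supported on one coset of $K(l)$ inside the big cell of $\mathcal U$, and transform under $K(l)$ by $\mu\circ\det$. Its Fourier transform is nonzero on an open set.

By weak approximation choose $T_0>0$ in that open set, unimodular at $p$ and at the primes to be avoided, with off-diagonal block in $M_r$. Let $\beta_1$ be its upper left block. Let $S$ contain $\Sigma$, the prime $l$, and the primes where $T_0$ is not unimodular. Enlarge $S$ so that $H(F_S)$ is transitive on the components of the Shimura variety of infinite level at $S$.

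At $v\in S\setminus\{l\}$ let $\Wh_T(f'_v)$ be $\mathbf e_v(\mathrm{tr}\,TZ)$ times the characteristic function of a small neighbourhood of $T_0$. Here the off-diagonal block of $Z$ is a large scalar, so that $f'_v$ is supported on $\mathcal U$. One coefficient of $\mathsf K=\mathsf K(f')$ is then a finite sum in which only $T_0$ survives. Hence $\mathsf K\neq0$.

\emph{Step 2: the primes in $Q$.} The form $\mathsf K$ generates a finite dimensional Hecke module. Its eigensystems lift to classical forms which transform under $K(l)$ by $\mu\circ\det$. After twisting by $\mu^{-1}$ these have depth zero at $l$. So by (H4) there is a wild inertia element $g_0$ above $l$ such that $g_0$ and its conjugate act by nontrivial scalars on all their residual Galois representations. Let $\mathcal G$ be the common kernel of these representations, of $\bar\chi_0$, of their conjugates, and of $\bar\epsilon$.

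Let $P_q$ be the Hecke operator of $H$ whose eigenvalue is the inverse of the doubling Euler factor at $q$. The unramified doubling identity says that $P_q$ applied to the spherical section is $d_{n,q}f_{0,q}$. So if we add $Q$ to $S$ and use $f_{0,q}$ at $q\in Q$, then $\mathsf K$ becomes $\mathsf K_Q=\prod_qP_q\mathsf K$. For admissible $q$ the operator $P_q$ is invertible on our Hecke module. Hence $\mathsf K_Q\neq0$. Only finitely many forms $\mathsf K_Q$ occur, as everything is defined over a finite field. It is therefore enough to find $k$ for one $\mathsf K_Q$.

\emph{Step 3: theta series.} For $\mathsf v\in\sigma$ take $\Phi_2(x)=1_{M_r}(x')\sigma(x')^{-1}\mathsf v$, where $x'$ consists of the first $r$ rows of $x$. Let $\phi$ be the characteristic function at $S$ of a small neighbourhood of a matrix with $x'=1$. The term of least trace in $\vartheta(\phi,\Phi_2)$ is then $\mathsf v$. So these series generate the bundle of weight $\sigma$ at the generic point of one component.

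Take products of finitely many $H(F_S)$-translates of these series with translates of $\mathsf K_Q$. For small $K'$ they generate a submodule of full rank in $(\mathcal S_r\otimes\sigma/\varpi)^{K'\times M_r}$, over the ring $\mathcal B$ of functions on the ordinary locus of level $K'$.

Let $a\in\cO_F$ be the square of an $S$-unit, highly divisible by every prime of $S$. We take for $K'$ the stabilizer of a symmetric theta structure for $a$ times the principal polarization. The theta constants of a type divisible by $8$ give an immersion of the moduli space of abelian varieties with such structures \cite[\S6]{Mum}. They have no common zero on the minimal compactification \cite[V.2]{FC}. Our Shimura variety embeds in that moduli space. Indeed, two $\cO_\K$-actions compatible with the polarization differ by endomorphisms of bounded Rosati norm, so they coincide if they agree on the $a$-torsion.

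Monomials of degree $k$ in the theta constants restrict to series $\vartheta(\phi,1)$, up to a common locally constant unit. Let $\mathcal A\subset\mathcal B$ be the span of these series over all $k$ divisible by $4(p-1)$. It is a subring. The absence of common zeros makes $\mathcal B$ finite over $\mathcal A$, and the immersion makes it birational. So $\mathcal A$ contains an ideal of $\mathcal B$ which contains a non-zero-divisor.

Products of theta series are theta series. Hence the forms $\vartheta(\phi,\Phi_2)\cdot h\mathsf K_Q$ of level $K'$, for all $k$ and $h\in H(F_S)$, span a space containing $b\cdot(\mathcal S_r\otimes\sigma/\varpi)^{K'\times M_r}$ for some non-zero-divisor $b\in\mathcal B$.

\emph{Step 4: the Cartier operator.} Suppose $\ell\circ\mathrm{Tr}$ kills this space. Let $\mathcal S$ and $\mathcal S'$ be the cusp forms modulo $\varpi$ of Igusa level $p$ and tame levels $K$ and $K'$. Composing $\ell$ with the trace for $\GL_r(\cO_\K/p)$ gives a functional on $\mathcal S\otimes\sigma$. It is nonzero by (H3), and it is an eigenvector of $U$ with nonzero eigenvalue. It kills $\mathfrak a\otimes\sigma$, where $\mathfrak a=\mathrm{Tr}(b\mathcal S')$. The ideal $\mathfrak a$ contains a non-zero-divisor because the tame covering is generically \'etale. This contradicts Lemma \ref{cartier}.
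\end{proof}

\section{Patching of Selmer Complexes}
Fix $S$, $k_0$, $\mathcal G$ and $g_0$ as in Proposition \ref{prim}, for both $\chi_0$ and $\chi_0^{-c}$. Let $\mathscr Y$ be the list of the $W(j)$ with $|j|\leq k_0$ and the characters $\xi$ with $1\leq i\leq2k_0$. Let $\mathscr Y^+$ be obtained by omitting the $W(j)$ with $j<0$.

\subsection{Patched Primes}
Fix a conjugation-stable finite set $B$ of primes of $\K$, away from $Sp$, which generates the class group. Let $\K^\sharp_t$ be generated by the $p^t$-th roots of all $B$-units. If $\mathfrak q$ splits in $\K^\sharp_t$, there is a unique character $\psi_{\mathfrak q}:G_\K\to\Z/p^t$ which is unramified outside $\mathfrak q$, trivial at $B$, and given by the power residue symbol on the units at $\mathfrak q$. If $a_u$ generates $u\neq\mathfrak q$ in the ring of $B$-integers, then
\begin{equation}\label{kummer}
\psi_{\mathfrak q}(\Fr_u)=\pm(\text{the Kummer cocycle of $a_u$, evaluated at }\Fr_{\mathfrak q}).
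\end{equation}

Fix a non-principal ultrafilter on the indices $\nu\geq1$. A \emph{patched prime} is a sequence $q=(q_\nu)$ of admissible primes which split in $\K^\sharp_{t_\nu}$, where $t_\nu\to\infty$. A finite set $\cQ$ of distinct patched primes gives sets $Q_\nu$. It also gives rings $R_\nu$, where $\Delta$ is cut out by the $\psi_{\mathfrak q}$ and $\psi_{\bar{\mathfrak q}}$. The inverse limit over $i$ of the ultraproducts of the $R_\nu/\mathfrak m^i$ is
$$R_\cQ=\cO^*[[\Gamma]][[x_{\mathfrak q},x_{\bar{\mathfrak q}}:q\in\cQ]],$$
where $\cO^*$ is a complete discrete valuation ring unramified over $\cO$. The character $\chi$ now includes the factors $(1+x_{\mathfrak q})^{\psi_{\mathfrak q}}$.

The elements $\cL^{S\cup Q_\nu}$ patch to an element $\cL\in R_\cQ$. The Selmer complexes have bounded ranks, so they patch to complexes $C(Y)$. Setting $x_{\mathfrak q}=x_{\bar{\mathfrak q}}=0$ takes $\cL$ and $D(Y)$ to those for $\cQ\setminus\{q\}$, multiplied by the Euler factors at $q$. The Euler factors for $\cL$ and $D(W)$ agree. Proposition \ref{FE} holds in $R_\nu$ after multiplication by $\prod x_{\mathfrak q}x_{\bar{\mathfrak q}}$, so it holds in $R_\cQ$.

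A \emph{point} $z$ is a continuous map from $R_\cQ$ to the integers of a complete discretely valued field $L$. We take $L$ to be finite over $\cO^*[\frac1p]$, or a Laurent series field over $\cO^*/\varpi$. A point comes from maps $R_\nu\to A_\nu$, where the $A_\nu$ are truncated discrete valuation rings with lengths tending to infinity.

Cohomology at $z$ is computed by patched cochains, which are functions on the ultrapower $\bG$ of $G_\K$. Cup products and Poitou-Tate duality pass to the limit, since at each finite precision the cohomology has bounded length; compare \cite[\S2]{Sw}. Let $\bG^0$ consist of the elements of the ultrapower of $\mathcal G$ which act trivially on every $\K^\sharp_t$. Given $g\in\bG^0$ and finitely many patched cochains, Chebotarev's theorem gives a patched prime whose Frobenius at $\mathfrak q$ has the same effect on them as $gg_0$. The wild element $g_0$ has no effect on any cochain used below, so we say that this prime \emph{has Frobenius $g$}.

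We call $\cQ$ \emph{nondegenerate} if $|\cQ|\geq2$ and the following hold.
\begin{itemize}
\item[(a)] The vectors $(\psi_{\mathfrak q}(\Fr_u))_{\mathfrak q}$, for the places $u$ of $\K$ above $Sp$, are linearly independent.
\item[(b)] The locus where some $Y\in\mathscr Y$ has nonzero local cohomology at a prime of $\cQ$ has codimension at least two.
\end{itemize}
Such sets exist. We get (a) from \eqref{kummer} and Kummer theory. For (b) it suffices that each of $\chi(\Fr_{\mathfrak q})$, $\chi(\Fr_{\bar{\mathfrak q}})$ and $\chi'(\Fr_q)$ involves the variables of another prime. By \eqref{kummer} this is achieved by adding one last prime, whose Frobenius is a general product of inertia elements at the earlier ones. The image of $\bG^0$ in the anticyclotomic group is open. So we may fix a nondegenerate $\cQ_0$ all of whose Frobenius elements are nontrivial in $\Gamma$. Its Euler factors are then nonzero in $\cO^*[[\Gamma]]$.

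\begin{definition}
A point is \emph{good} if it satisfies the following, both for $\chi$ and for $\chi^{-c}$.
\begin{itemize}
\item[(G1)] No $Y\in\mathscr Y$ has local cohomology at a place above $S$.
\item[(G2)] No $Y\in\mathscr Y$ has local cohomology at a prime of $\cQ$.
\item[(G3)] Above $p$, no $Y\in\mathscr Y$ has $1$ or $\epsilon$ as a constituent.
\item[(G4)] For some product $\iota$ of inertia elements at $\cQ$, none of $\chi(\iota)$, $\chi^c(\iota)$, $\chi\chi^c(\iota)$ is $\pm1$.
\end{itemize}
\end{definition}
These conditions are open. For nondegenerate $\cQ$ the last three fail only in codimension at least two. The first fails on finitely many prime divisors, which we call \emph{exceptional}. Each lies in a set $\chi(\Fr_u)=\mathrm{const}$ or $\chi'(\Fr_v)=\mathrm{const}$, with $u|v\in S$. By (a) it belongs to only one $v$.

\subsection{Choosing Primes}
Let $z$ satisfy (G2), (G3) and (G4). In characteristic zero let $Y$ run over $\mathscr Y$. In characteristic $p$ suppose $z$ is good, and consider a single $Y\in\mathscr Y$. Near $z$ let $C^{\mathrm{ur}}(Y)$ be the Selmer complex with unramified conditions at $S$. It equals $C(Y)$ if $z$ is good. Let $H_Y$ be its $H^1$ at $z$, and $H_Y^*$ the dual Selmer group. By (G2) and (G3) they inject into global cohomology.

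Let $\mathbf N\subset\bG^0$ be the common kernel of $\rho$, of the $R_\cQ$-valued character $\chi$, and of their conjugates.

\begin{lemma}\label{span}
The image of $\mathbf N$ in $\bigoplus_Y\Hom(H_Y,Y)\oplus\Hom(H_Y^*,Y^\vee(1))$ spans this space over $L$.
\end{lemma}
\begin{proof}
The element $\iota$ is central modulo $\mathbf N$ and acts by nontrivial scalars. So restriction to $\mathbf N$ is injective on $H^1$. The $Y$ and $Y^\vee(1)$ are absolutely irreducible. By (G4) the only isomorphisms among them over $\K$ are between $\xi$ and $\xi\eta$, or between their duals. In that case the classes lie in different eigenspaces of complex conjugation. The span is a subrepresentation. If it were proper, a nonzero combination of the classes in one isotypic part would vanish on $\mathbf N$.
\end{proof}

\begin{lemma}\label{generic}
We can add to $\cQ$ patched primes whose Euler factors are units at $z$, so that the following holds. The $C^{\mathrm{ur}}(Y)$ are given near $z$ by square matrices which vanish at $z$, and the differentials of all their entries are linearly independent. They remain independent on a space of tangent vectors which kills $d\chi(\Fr_u)$ for all $u$ above $S$.
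\end{lemma}
\begin{proof}
Take matrices of minimal size. The derivative in the direction $x_{\mathfrak q}$ is the height pairing of $\alpha\in H_Y$ and $\beta\in H^*_Y$ with respect to $\psi_{\mathfrak q}$ \cite[\S11]{Nek}. For $Y=\xi$ we may compute it over $\K$, by the projection formula.

The class $\alpha\cup\beta$ is locally trivial, so it is the coboundary of a cochain $\mathsf b$ once we allow ramification at $B$. The local conditions provide local primitives $\mathsf b_u$. Up to sign the pairing is $\sum_u\psi_{\mathfrak q}(\mathsf b_u-\mathsf b)$, where $\mathsf b_u-\mathsf b$ is viewed in $\K_u^\times\hat\otimes L$.

Let $\mathfrak q$ have Frobenius $g\in\iota\mathbf N$, so that its Euler factors are units at $z$. The term at $u\neq\mathfrak q$ is $\psi_{\mathfrak q}(\Fr_u)$ times a number independent of $\mathfrak q$. The term at $\mathfrak q$ is
$$\pm\big(\langle(g-1)^{-1}\alpha(g),\beta(g)\rangle-\mathsf b(g)\big).$$
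Take two primes, with Frobenius $\iota$ and $\iota[n_1,n_2]$, where $n_1,n_2\in\mathbf N$. The commutator does not affect $\alpha$, $\beta$, or the Kummer cocycles in \eqref{kummer}. So the difference of the two directions kills each $d\chi(\Fr_u)$, and the difference of the two pairings is
$$\pm\big(\langle\alpha(n_1),\beta(n_2)\rangle-\langle\alpha(n_2),\beta(n_1)\rangle\big).$$
By Lemma \ref{span} these expressions span $\bigoplus_Y(H_Y\otimes H_Y^*)^\vee$. Finitely many such pairs of primes therefore suffice.
\end{proof}

The determinant of a generic matrix is irreducible. So in the situation of the lemma, each determinant is a unit or a prime in the local ring at $z$. These primes are distinct and not exceptional. The next lemma uses primes of Kolyvagin type.

\begin{lemma}\label{koly}
Let $z$ be good of characteristic zero, and enlarge $\cQ$ as in Lemma \ref{generic}. Add one more prime $q'$ with Frobenius $\iota$. Let $Y$ be $W$ or one of the $\xi$, and suppose $D(Y)$ vanishes at $z$. Then there is a point $z'$, arbitrarily close to $z$, at which $D(Y)$ vanishes and the other determinants do not. There is also a further patched prime $q$ such that, in the local rings at $z'$:
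\begin{itemize}
\item[(i)] If $Y=W$, the Euler factors at $q$ of all $W(j)$ are unit multiples of one element $\mathsf y$, and those of the $\xi$ are units. If $Y$ is one of the $\xi$, the same holds with the roles exchanged. The elements $\mathsf y$ and $D(Y)$ are part of a regular system of parameters.
\item[(ii)] The determinant $D(Y)$ for $\cQ\cup\{q\}$ has nonzero differential at $z'$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\iota'$ generate tame inertia at $\mathfrak q'$. Near $z$, the entries of the matrices and the values $\chi(\iota')$ and $\chi^c(\iota')$ are independent coordinates. We choose $z'$ so that the matrix of $Y$ has corank one and the others are invertible.

If $Y$ is one of the $\xi$, put $g=\iota'$ and $\mathsf y=\chi\chi^c(\iota')-1$. Choose $z'$ with $\mathsf y=0$ and $\chi(\iota')\neq1$.

Let $Y=W$. By (Irred) the identity component of the monodromy group of $\rho$ is reductive with scalar center. By Sen's theorem it contains elements with distinct eigenvalues, and hence so does its derived group. So the closure of the second derived subgroup of $\mathcal G$ contains $g_1$ such that $\rho(g_1)$ has distinct eigenvalues, all close to $1$. Let $\lambda$ be one of them. Put $g=g_1\iota'$ and $\mathsf y=\chi(\iota')-\lambda$. Choose $z'$ with $\mathsf y=0$ and $\chi^c(\iota')$ general.

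In both cases (i) holds for any prime with Frobenius in $g\mathbf N$, since $\epsilon(g)=1$. Let $\alpha$ and $\beta$ span $H_Y$ and $H_Y^*$ at $z'$. By Lemma \ref{span} we can change $g$ within $g\mathbf N$ so that $\alpha(g)$ and $\beta(g)$ are nonzero in the one dimensional spaces of $g$-coinvariants. Let $q$ have Frobenius $g$.

By duality, the condition on $\beta$ shows that relaxing the local condition at $q$ does not enlarge $H_Y$. The condition on $\alpha$ shows that $\alpha\cup\psi_{\mathfrak q}$ is nonzero locally at $\mathfrak q$. So the new matrix has corank one at $z'$, and its determinant has nonzero derivative in $x_{\mathfrak q}$.
\end{proof}

\section{The Lattice Construction}
\begin{proposition}\label{ribet}
Let $\cQ\supseteq\cQ_0$, and let $z$ be a point of either characteristic with $\cL(z)=0$. Then $C(Y)$ is not acyclic at $z$ for some $Y\in\mathscr Y^+$.
\end{proposition}
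\begin{proof}
The conclusion is a closed condition, so we may take $z$ very general in a component of the zero set of $\cL$. Then $\mathsf d(z)\neq0$ for a suitable inertia element at $\cQ$. Moreover, at each $u|p$, no character $\chi^a(\chi^c)^b$ with $(a,b)\neq(0,0)$ lies in the group generated by $\epsilon$ and the $\theta_{u,i}$. Indeed, such a relation imposes one condition on inertia and, by (a), an independent condition on Frobenius.

\emph{First occurrence.} Let $v_{k,\nu}$ be the valuation of the image of $\mathfrak c_k$ in $A_\nu$. By Proposition \ref{interp} we have $v_{0,\nu}\to\infty$. By Proposition \ref{prim} some $v_{k,\nu}$ with $k\leq k_0$ is bounded. So there is $1\leq j\leq k_0$ with $v_{j-1,\nu}-v_{j,\nu}\to\infty$.

Choose a form $\Theta_j(f,\Phi)$, spherical outside $S\cup Q_\nu$, with a coefficient of valuation $v_{j,\nu}$. Divide it by that coefficient, and reduce it to precision $v_{j-1,\nu}-v_{j,\nu}$. By Proposition \ref{tower} we get a cuspidal eigenform. Lemma \ref{lift} gives Hecke algebras $\mathbb T_\nu$, with maps which patch to the eigenvalues in Proposition \ref{tower} for $k=j$.

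Let $\mathsf E_\nu$ be the image of $\mathbb T_\nu[G_\K]$ in $\prod_x\mathrm{End}(\rho_x)$. It is a Cayley-Hamilton algebra \cite{Ch}. The image of $G_\K$ in it is an extension of a fixed finite group by a pro-$p$ group, and it is ramified at boundedly many primes. So it has boundedly many topological generators. By Shirshov's height theorem, $\mathsf E_\nu$ has boundedly many generators as a $\mathbb T_\nu$-module.

\emph{Idempotents.} At $u|p$ our patched representation has four blocks: $X$, the plus part and the quotient of $\rho^c\chi\chi^{-c}$, and $X'$. Let $I_0$ be the set of diagonal characters of the first two blocks. Suppose $I$ is another set of $r+j$ diagonal characters, with $a$ members from $X$ and $b$ from $X'$. Then the ratio of the products over $I$ and $I_0$ is $\chi^{-b}(\chi^c)^{a-j}$ times a fixed character.

By (Dist) and the choice of $z$, there is therefore an element $\gamma_u$ of the decomposition group in $\bG$ with two properties. Its eigenvalues on different blocks are different. And $I_0$ is the only set of $r+j$ eigenvalues whose product, divided by the product of the others, equals $\delta_u(\gamma_u)$.

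Adjoin to $\mathbb T_\nu$ the universal factorizations of the characteristic polynomials of the $\gamma_u$ into four factors of the appropriate degrees. This gives free $\mathbb T_\nu$-algebras $\mathbb T'_\nu$ of bounded rank. Let $\mathbf T$ and $\bE$ be the ultraproducts of $\mathbb T'_\nu$ and $\mathsf E_\nu\otimes\mathbb T'_\nu$. Then $\bE$ is a finite $\mathbf T$-module, and the four blocks define a map $\mathbf T\to L$. Let $\mathfrak p$ be its kernel. In $\bE_{\mathfrak p}$ let $e_u$ be the spectral idempotent of $\gamma_u$ for the first block, and $e^-_u$ that for the last two.

Let $s=(s_\nu)\notin\mathfrak p$ be divisible by the resultants of the factors. For almost all $\nu$ there is a characteristic zero point of $\mathbb T'_\nu$ with $s_\nu\neq0$. Otherwise $s_\nu$ would be nilpotent, and of bounded exponent since $\mathbb T_\nu$ is reduced. Likewise $\mathbb T'_\nu[1/s_\nu]$ is \'etale over $\mathbb T_\nu$. So an element of $\bE$ which vanishes at all such points is killed by a bounded power of $s$.

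Take $s$ to include also the inequalities which single out $I_0$. At the points with $s_\nu\neq0$ we then have $\rho^+_{x,u}=\ker e_u^-$, by Lemma \ref{lift}(i). Therefore
\begin{equation}\label{local}
e_u^-\,g\,e_u=0\quad\text{in }\bE_{\mathfrak p},\ \text{for all $g$ in the decomposition group at $u$.}
\end{equation}

Fix one of the $e_u$ and call it $e$. We claim that $(1-e)\bE_{\mathfrak p}e\neq0$. All the $e_u$ have the same image modulo the radical, so they are conjugate. If the claim failed, we would also have $(1-e)e_u=0$ for all $u$. These finitely many identities would hold at some classical point $x$. The image of $e$ would then be a nonzero subrepresentation of $\rho_x$, equal to the image of each $e_u$ and so contained in each $\rho^+_{x,u}$. This contradicts Lemma \ref{lift}(ii).

\emph{The Selmer class.} By Nakayama's lemma, the patched representation $(\bE\otimes_{\mathbf T}L)e$ has a constituent outside $X$. Let $\mathsf M$ be a quotient of least length with this property. There is an exact sequence
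$$0\to Z\to\mathsf M\to\mathsf M'\to0,$$
where $Z$ is $\rho^c\chi\chi^{-c}$ or some $\chi^{-c}\epsilon^b$, and all constituents of $\mathsf M'$ lie in $X$. It does not split, because $e\mathsf M$ generates $\mathsf M$ and $eZ=0$.

By \eqref{local}, the local subrepresentation generated by $e_u\mathsf M$ is killed by $e^-_u$. It maps onto $\mathsf M'$. It meets $Z$ inside $Z_u^+$ in the first case, and trivially in the second. So the extension is a nonzero Selmer class for $\Hom(\mathsf M',Z)$. By d\'evissage, the Selmer complex of some $\Hom(\chi\epsilon^{1-a},Z)$ with $1\leq a\leq j$ has nonzero $H^1$.

In the first case this representation is the conjugate of $W(a-1)$. In the second it is $(\chi\chi^c)^{-1}\epsilon^{a+b-1}$, with the strict condition above $p$. Decomposing under $\mathrm{Gal}(\K/F)$ then gives a nonzero class for one of the $\xi$.
\end{proof}

\section{Proof of the Main Conjecture}
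We write $D=D(W)\in R_\cQ$.

\begin{proposition}\label{goodpoint}
Let $\cQ\supseteq\cQ_0$. Then $\cL$ and $D$ generate the same ideal near any good point $z$ of characteristic zero.
\end{proposition}
\begin{proof}
We may add primes whose Euler factors are units at $z$, and later set their variables to zero. So we may assume that we are in the situation of Lemma \ref{koly}. By Proposition \ref{ribet}, near $z$ we have
$$\cL=\text{unit}\cdot\prod_{Y\in\mathscr Y^+}D(Y)^{m_Y},\qquad m_Y\geq0,$$
where the product is over those $Y$ for which $D(Y)$ vanishes at $z$.

Suppose $Y$ is one of the $\xi$, and take $z'$ and $q$ from Lemma \ref{koly}. After adding $q$, the determinants which vanish at $z'$ are those of the characters $\xi$. Each has nonzero differential, so it is prime. Each restricts to a multiple of $\mathsf y$ on $x_{\mathfrak q}=x_{\bar{\mathfrak q}}=0$. By Proposition \ref{ribet} the new $\cL$ is a unit times a product of these primes. But its restriction is a unit times $D(Y)^{m_Y}$, which is prime to $\mathsf y$. Hence the product is empty and $m_Y=0$.

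So near good points the zeros of $\cL$ lie among those of the $D(W(j))$ with $j\geq0$. Apply this to $\chi^{-c}$. By conjugation and global duality, near a good point the complex of $\rho\chi^c(j)$ is acyclic exactly where $C(W(-j))$ is. Proposition \ref{FE} therefore places the zeros of $\cL$ among those of the $D(W(j))$ with $j\leq0$. These primes are distinct by Lemma \ref{generic}. We conclude that, for every $\cQ\supseteq\cQ_0$, the good zeros of $\cL$ in characteristic zero are zeros of $D$.

Thus $\cL$ is a unit times $D^m$ near $z$. If $D(z)=0$, apply Lemma \ref{koly} with $Y=W$. After adding $q$, the points near $z'$ which are not good satisfy $x_{\mathfrak q}=\mathsf y=0$, a condition of codimension two. The new $D$ is prime at $z'$, so the new $\cL$ is a unit times its $m'$-th power for some $m'$. Restricting to $x_{\mathfrak q}=x_{\bar{\mathfrak q}}=0$ gives
$$\mathsf y\,D^m=\text{unit}\cdot(\mathsf y\,D)^{m'}.$$
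Hence $m'=1$ and $m=1$.
\end{proof}

\begin{proposition}\label{quotient}
There is a nondegenerate $\cQ\supseteq\cQ_0$, whose new Euler factors are nonzero in $R_{\cQ_0}$, such that $\varpi$ divides neither $\cL$ nor $D$. The quotient $\mathsf U=\cL/D$ lies in $R_\cQ$. Its prime factors are exceptional and belong to primes of $\Sigma$.
\end{proposition}
\begin{proof}
Choose a good point of characteristic $p$, and apply Lemma \ref{generic} there to each $Y\in\mathscr Y^+$ in turn. Then each $C(Y)$ is acyclic at the generic point of the special fiber. So $\varpi\nmid D$, and $\varpi\nmid\cL$ by Proposition \ref{ribet}. By Proposition \ref{goodpoint} the divisor of $\mathsf U$ is exceptional.

We show that $\mathsf U$ has no pole. The factors of $\mathcal E(\chi)$ have the form $1-a\chi(\Fr_u)$, and those of $\mathcal E(\chi^{-c})$ have the form $1-a'\chi(\Fr_u)^{-1}$. The numbers $a$ and $a'$ have complex absolute value less than $1$. With (a), this shows that the two products are coprime. So $\mathcal E(\chi)$ divides $\cL$, by Proposition \ref{FE}.

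Let $z$ be a general point of an exceptional divisor, and enlarge $\cQ$ by Lemma \ref{generic}. Near $z$ we have $D=\mathcal E(\chi)D^{\mathrm{ur}}$, where $D^{\mathrm{ur}}$ is a unit or a non-exceptional prime. It divides $\cL$ by Proposition \ref{goodpoint}. Hence $\mathsf U$ is regular at $z$, and it remains so when the new variables are set to zero.

Finally, $\mathsf U$ does not depend on $S$, since the Euler factors at $S\setminus\Sigma$ cancel. Make two choices of $S$ in Proposition \ref{prim} which meet only in $\Sigma$. From the start we use primes admissible for both, by intersecting the two groups $\mathcal G$ and multiplying the two elements $g_0$. A prime factor of $\mathsf U$ is exceptional for both choices, so it belongs to a prime of $\Sigma$.
\end{proof}

The same construction gives one set $\cQ$ for finitely many characters $\chi_0$.

\begin{proof}[Proof of Theorem \ref{det}]
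It suffices to show that $\mathsf U$ is a unit. We can then restrict to $R_{\cQ_0}$ and to $\cO^*[[\Gamma]]$, cancel nonzero Euler factors at each step, and descend to $\Lambda$ by faithful flatness. The theorem is also insensitive to enlarging $\Sigma$. Fix $t$ with $p^t>2n+1$.

\emph{Sufficiently ramified twists.} Suppose that at every place above $\Sigma$, the character $\chi_0\chi_0^c$ is ramified and $\rho\chi_0^{-1}$ has no unramified constituent. Then no exceptional divisor belongs to $\Sigma$, and $\mathsf U$ is a unit.

\emph{A congruence.} Suppose $Nv\equiv1\bmod p^t$ for all $v\in\Sigma$. At each such $v$ there are $p^t$ characters of inertia of order dividing $p^t$, and twisting by all but at most $2n+1$ of them makes $\chi_0$ sufficiently ramified at $v$. By the Grunwald-Wang theorem there is a character $\psi$ of $G_F$ of $p$-power order, unramified above $p$, with suitable restrictions at $\Sigma$.

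Add its other ramified primes to $\Sigma$. Then $\chi_0\psi$ is sufficiently ramified at all of $\Sigma$, so its $\mathsf U$ is a unit. Modulo $\varpi$, the elements $\cL$ and $D$ are nonzero, and up to units they are the same for $\chi_0$ and $\chi_0\psi$. So the element $\mathsf U\in R_\cQ$ for $\chi_0$ is a unit modulo $\varpi$, hence a unit.

\emph{Base change.} In general, choose a totally real abelian extension $F'/F$ with three properties: $p$ splits completely in $F'$; the field $F'$ is linearly disjoint from the Galois closure over $F$ of the field cut out by $\bar\rho$; and all primes above $\Sigma$ have norm $1$ modulo $p^t$. By \cite{AC,Mok}, $\pi$ has a base change to $\mathrm{U}(r,r)_{/F'}$ which satisfies our hypotheses. By the previous case, the theorem holds over $F'$ for any twist of $\chi_0$ ramified at further primes of norm $1$ modulo $p^t$.

Enlarge $\Sigma$ by the primes ramified in $F'/F$. For the characters $\psi$ of $\mathrm{Gal}(F'/F)$ let $\cL_\psi$, $D_\psi$ and $\mathsf U_\psi$ be attached to $\chi_0\psi$, with a common $\cQ$. Specialize the variables $1+x_{\mathfrak q}$ and $1+x_{\bar{\mathfrak q}}$ to $p$-power roots of unity such that no $D_\psi$ becomes zero. This is possible because such points are Zariski dense.

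At level $\nu$ this specialization is a twist by a finite order character ramified only at $Q_\nu$. By \eqref{eq:interp}, the product $\prod_\psi\cL_\psi$ becomes the $p$-adic $L$-function over $F'$ of that twist, pushed forward to $\Gamma$, times a constant independent of $\nu$. By Shapiro's lemma, $\prod_\psi D_\psi$ becomes the determinant over $F'$, pushed forward to $\Gamma$. Applying the theorem over $F'$ and passing to the limit, we find that $\prod_\psi\mathsf U_\psi$ specializes to a constant times a unit.

On the other hand, $\prod_\psi\mathsf U_\psi$ divides a product of elements $\chi(\Fr_u)-\mathrm{const}$ and $\chi'(\Fr_v)-\mathrm{const}$. Their specializations are not divisible by $\varpi$, since Frobenius elements have infinite order in the cyclotomic quotient of $\Gamma$. So the constant is a unit. As $R_\cQ$ is local and contains every $\mathsf U_\psi$, each $\mathsf U_\psi$ is a unit. Taking $\psi=1$ proves the theorem.
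\end{proof}

\end{document}
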